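\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sL}{\mathcal L}
\newcommand{\sC}{\mathcal C}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\ev}{ev}

\title{Adjoint classes and symplectic invariants of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32J27, 14E30, 14N35, 53D45}
\keywords{pseudoeffective threshold, rational curves, Gromov--Witten invariants, K\"ahler manifolds}

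\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold with K\"ahler form $\omega$. We prove that the pseudoeffective threshold of $K_X$ with respect to $\omega$ depends only on the symplectic manifold $(X,\omega)$, and we express it in terms of one-point Gromov--Witten invariants. This is a quantitative form of the theorem of Koll\'ar and Ruan on uniruledness. As a consequence, the two geometric constants in the Batyrev--Manin conjecture are symplectic invariants of a polarised manifold.
\end{abstract}

\maketitle

\section{Introduction}

Koll\'ar and Ruan raised the problem of deciding how much of the Mori theory of a variety is determined by the underlying symplectic manifold \cite{Rua93, Kol98}. They proved that uniruledness is a symplectic property \cite{Kol98, Rua99}. A compact K\"ahler manifold $X$ is uniruled exactly when $K_X$ is not pseudoeffective \cite{BDPP13, Ou25}, so their theorem concerns the vanishing of the \emph{pseudoeffective threshold}
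$$
\tau(X,\omega) := \min \{ t \geq 0 \ | \ K_X+t\omega \ \mbox{is pseudoeffective} \}
$$
of a K\"ahler class $\omega$. For uniruled $X$, this number is the parameter at which the MMP with scaling of $\omega$ reaches a Mori fibre space \cite{BCHM10, HX26}. It comes with a face of the cone of movable classes: we denote by $Q(X,\omega) \subset H_2(X,\R)$ the cone of classes of bidimension $(1,1)$ that are non-negative on all pseudoeffective classes and vanish on $K_X+\tau(X,\omega)\omega$. If $\omega=c_1(L)$, then $\tau(X,\omega)$ is the Fujita invariant $a(X,L)$, and $\dim Q(X,\omega)$ is the geometric invariant $b(X,L)$ of Batyrev and Manin \cite{BM90}.

We solve the problem of Koll\'ar and Ruan for these invariants, in every dimension and without assuming projectivity:

\begin{theorem} \label{theoremmain}
Let $X$ and $X'$ be compact K\"ahler manifolds with K\"ahler forms $\omega$ and $\omega'$. Let $\phi: X \to X'$ be a diffeomorphism such that $\phi^*\omega'=\omega$. Then we have
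$$
\tau(X,\omega)=\tau(X',\omega').
$$
If this number is positive, then $\phi_*$ maps $Q(X,\omega)$ onto $Q(X',\omega')$.

The same holds if $\phi^*\omega'$ and $\omega$ are only cohomologous and joined by a path of symplectic forms.
\end{theorem}

The proof compares two sets of homology classes. For $\beta \in H_2(X,\Z)$ we write $\deg\beta := -K_X\cdot\beta$.

\begin{definition} \label{definitionmain}
Let $X$ be a compact K\"ahler manifold. For a class $\beta$ with $\deg\beta \geq 2$ we set
$$
N_\beta := \int_{[\Mbar_{0,1}(X,\beta)]^{\rm vir}} \psi^{\deg\beta-2} \cup \ev^*[{\rm pt}] \in \Q.
$$
A class is free if it is represented by a free morphism $\PP^1 \to X$. If $X$ is uniruled, $\omega$ is a K\"ahler class and $d \geq 2$ is an integer, we set
$$
A_d(X,\omega) := \min \{ \omega\cdot\beta \ | \ \beta \ \mbox{is free and} \ \deg\beta \geq d \}.
$$
\end{definition}

The numbers $N_\beta$ are symplectic deformation invariants. For a Fano manifold they are the coefficients of the quantum period \cite{CCGGK13}. In general they are virtual counts, and a class with $N_\beta \neq 0$ need not be movable (cf. Remark \ref{remarkexamples}). Our first step is to show that they nevertheless determine every $A_d$:

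\begin{theorem} \label{theoremGW}
Let $X$ be a compact K\"ahler manifold, and let $\beta \in H_2(X,\Z)$ be a class with $\deg\beta \geq 2$.
\begin{enumerate}
\item If $N_\beta \neq 0$, there exists a free class $\beta'$ such that $\deg\beta' \geq \deg\beta$ and $\beta-\beta'$ is the class of an effective $1$-cycle, possibly zero.
\item If $\beta$ is a free class attaining the minimum $A_d(X,\omega)$ for some $d$ and some K\"ahler class $\omega$, then $N_\beta>0$.
\end{enumerate}
\end{theorem}

In the second step we recover the threshold from the sequence $(A_d)$.

\begin{theorem} \label{theoremthreshold}
Let $X$ be a uniruled compact K\"ahler manifold, and let $r$ be the dimension of the general fibre of its MRC-fibration. For every K\"ahler class $\omega$ and every $d \geq 2$ we have
$$
d \ \leq \ \tau(X,\omega)\, A_d(X,\omega) \ \leq \ d+r.
$$
\end{theorem}

Together the two steps give a formula for the threshold.

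\begin{corollary} \label{corollaryformula}
Let $\omega$ be a K\"ahler class on a compact K\"ahler manifold $X$. Then, with the convention $\sup\emptyset=0$, we have
$$
\tau(X,\omega) = \sup \left\{ \frac{-K_X\cdot\beta}{\omega\cdot\beta} \ \Big| \ N_\beta \neq 0 \right\}.
$$
In particular $K_X+\omega$ is pseudoeffective if and only if $(K_X+\omega)\cdot\beta \geq 0$ whenever $N_\beta \neq 0$.
\end{corollary}

The argument of Koll\'ar and Ruan deals with curves of minimal area through a general point, which cannot degenerate. It gives the symplectic invariance of $A_2$, and this determines $\tau$ only up to a factor depending on the dimension. For large $d$ the moduli spaces can have boundary components of excess dimension. We show that the relevant power of $\psi$ vanishes on them. Other results on the problem of Koll\'ar and Ruan concern extremal rays of threefolds \cite{Rua93} and rational connectedness of threefolds \cite{Voi08, Tia12}. The behaviour of our invariants under \emph{holomorphic} deformation is studied in \cite{LT17, Sen19} for projective families, and the pseudoeffectivity of adjoint classes in K\"ahler families is studied in \cite{HLR26, LW26}. These results do not compare two complex structures that merely share a symplectic form, and we are not aware of an earlier proof of Theorem \ref{theoremmain} in dimension at least three.

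Several ideas in the proof come from earlier work. The contraction of the space of stable maps in Section \ref{sectionGW} goes back to Givental \cite{Giv96}; its weighted form appears in \cite{MM07}. Point descendants are closely related to counts of curves with a tangency condition \cite{CM18, Ton18}, and the numbers $A_d$ are K\"ahler analogues of the capacities of McDuff and Siegel \cite{MS24}. The degeneration argument in Section \ref{sectionthreshold} builds on the method of Miyaoka and Mori \cite{MM86} and on its optimal form due to Jovanovic, Lehmann and Riedl \cite{JLR25}. The passage from the MRC-fibre to $X$ is the argument of \cite[Lemma 3.3]{HP15}. Ou's preprint \cite{Ou25} is needed only when $X$ is not projective.

We do not prove that the supremum in Corollary \ref{corollaryformula} is attained. The method also gives no information on the Kodaira dimension of a non-uniruled manifold.

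\section{Notation} \label{sectionnotation}

Manifolds are connected, and we use the same letter for a K\"ahler form and its class. A class is pseudoeffective if it contains a closed positive $(1,1)$-current.

A morphism $f: \PP^1 \to X$ is \emph{free} if it is non-constant and $f^*T_X$ is globally generated. We allow multiple covers. A free class has degree at least two. The deformations of a free morphism cover a non-empty open subset of $X$, so a free class is non-negative on every pseudoeffective class. Effective $1$-cycles of bounded area lie in finitely many homology classes, so the minimum defining $A_d$ exists.

A compact K\"ahler manifold $X$ has an almost holomorphic MRC-fibration $X \dashrightarrow Z$ \cite{Cam92, Cam04}. We may take $Z$ to be a compact K\"ahler manifold, and it is not uniruled (\cite{GHS03}, cf. \cite[Rem.3.2]{HP15}). A general fibre $F$ is a rationally connected projective manifold with trivial normal bundle. In particular $F$ is simply connected and $H^0(F,\Omega^2_F)=0$. A morphism $\PP^1 \to F$ has the same degree in $F$ and in $X$, and it is free in $F$ if and only if it is free in $X$. If $F$ is very general, every rational curve meeting $F$ is contained in $F$.

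We will use two results on pseudoeffective classes.

\begin{theorem} \label{theoremBDPP}
\begin{enumerate}
\item \cite{BDPP13} A $\Q$-divisor on a projective manifold that is not pseudoeffective has negative degree on the members of some covering family of curves.
\item \cite{BDPP13}, \cite[Thm.1.1]{Ou25} The canonical class of a non-uniruled compact K\"ahler manifold is pseudoeffective.
\end{enumerate}
\end{theorem}

The next statement is a variant of P\u aun's theorem on relative adjoint classes \cite{Pau17}.

\begin{theorem} \cite[Thm.5.2]{CH20} \label{theoremCH}
Let $Y \to Z$ be a surjective morphism with connected fibres between compact K\"ahler manifolds. Suppose that the general fibre $F$ is simply connected and $H^0(F,\Omega^2_F)=0$. Let $\alpha$ be a K\"ahler class on $Y$ such that $K_F+\alpha|_F$ is pseudoeffective. Then $K_{Y/Z}+\alpha$ is pseudoeffective.
\end{theorem}

We denote by $\Mbar_{0,1}(X,\beta)$ the space of stable maps $(C,s,f)$ of genus zero and class $\beta$ with one marked point $s$. It carries the evaluation map $\ev(C,s,f)=f(s)$ and the orbifold line bundle $\sL$ with fibre $T^*_sC$. We set $\psi:=c_1(\sL)$ and $M_x(\beta):=\ev^{-1}(x)$.

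For the construction of the virtual class we refer to \cite{FO99, LT98, Rua99, Par16}, and for descendants to \cite{HLR08}. We only need the following standard properties, where $k:=\deg\beta-2$.
\begin{itemize}
\item[(GW1)] The numbers $N_\beta$ depend only on the deformation class of the symplectic form.
\item[(GW2)] For every $x \in X$ there exists a class $[M_x(\beta)]^{\rm vir} \in H_{2k}(M_x(\beta),\Q)$ such that $N_\beta=\psi^k\cdot[M_x(\beta)]^{\rm vir}$.
\item[(GW3)] The open subset of $M_x(\beta)$ formed by the free morphisms $\PP^1 \to X$ is a complex orbifold of dimension $k$. The virtual class restricts to its fundamental class.
\end{itemize}
In general (GW2) refers to \v Cech homology. We will only use it when $M_x(\beta)$ is the topological space of a projective scheme.

\section{Descendants and free curves} \label{sectionGW}

All the curves that we have to consider lie in a fibre of the MRC-fibration. We therefore start in the following setting.

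\begin{assumption} \label{assumption}
Let $F \subset \PP^m$ be a complex projective manifold of dimension $r \geq 1$, with hyperplane class $H$ and homogeneous coordinates $z_0,\ldots,z_m$ such that $z_0|_F \neq 0$. Let $e \geq 0$ be an integer, and let $M$ be the stack of one-pointed stable maps of genus zero to $F$ whose $H$-degree lies between $1$ and $e$.

Let $\Sigma \subsetneq F$ be a closed subvariety containing $F \cap \{z_0=0\}$ and the images of all non-constant morphisms $\PP^1 \to F$ of $H$-degree at most $e$ that are not free.
\end{assumption}

Such a subvariety exists by \cite[II.3.10, II.3.11]{Kol96}. For $x \in F\setminus\Sigma$ we denote by $M_x$ the coarse space of $\ev^{-1}(x) \subset M$, a projective scheme. Let $U_x \subset M_x$ be the open subset where the source curve is irreducible. By the choice of $\Sigma$ it consists of free morphisms.

\subsection{The cotangent line class}

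Given a stable map $(C,s,f)$ in $M$, let $C_0$ be the irreducible component of $C$ containing $s$. The connected components of the closure of $C\setminus C_0$ will be called the \emph{branches}. They are attached at distinct points $p_j \in C_0\setminus\{s\}$, and by stability their $H$-degrees $e_j$ are positive.

\begin{lemma} \label{lemmacontraction}
Under the Assumption \ref{assumption}, some positive power of $\sL$ is generated on $\ev^{-1}(F\setminus\Sigma)$ by a finite-dimensional space of sections $V$ with the following properties. For $x \in F\setminus\Sigma$ let $\Phi: M_x \to \PP(V^*)$ be the induced morphism. Then
\begin{enumerate}
\item the point $\Phi(C,s,f)$ depends only on the pointed map $(C_0,s,f|_{C_0})$ and the divisor $\sum e_jp_j$ on $C_0$;
\item the restriction of $\Phi$ to $U_x$ has finite fibres.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(C,s,f)$ be a stable map of $H$-degree $e'$ with $f(s) \notin \Sigma$. Choose an isomorphism $w: C_0 \to \PP^1$ such that $w(s)=\infty$. We can write $f|_{C_0}=[P_0:\ldots:P_m]$ with coprime polynomials $P_i(w)$, where $P_0$ is monic. Since $z_0(f(s)) \neq 0$, we have $\deg P_i \leq \deg P_0 = e'-\sum e_j$. Set
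$$
Q_i := P_i\cdot\prod_j \big(w-w(p_j)\big)^{e_j} = \sum_{\nu=0}^{e'} q_{i,\nu}\, w^{e'-\nu}.
$$
After a unique translation of $w$ we have $q_{0,1}=0$. The coordinate $w$ is then determined up to a scalar, and replacing $w$ by $\lambda w$ multiplies $q_{i,\nu}$ by $\lambda^\nu$. Thus
$$
\sigma_{i,\nu} := q_{i,\nu}\; d(1/w)_s^{\otimes\nu} \in (T_s^*C)^{\otimes\nu}
$$
does not depend on any choice.

We claim that $\sigma_{i,\nu}$ is a regular section of $\sL^{\otimes\nu}$. Let $\sC \to T$ be a family of such stable maps with marked section $s$. The line bundle $\sO_{\sC}(s)$ is relatively generated, and its direct image is locally free of rank two. Locally on $T$ it defines a morphism $w: \sC \to \PP^1$ which sends $s$ to $\infty$, is an isomorphism on each $C_0$ and contracts the branches. Hence $(f,w)$ is a family of stable maps of bidegree $(e',1)$ to $\PP^m\times\PP^1$. By Givental's lemma (\cite{Giv96}, \cite[Lemma 2.6]{LLY97}) the assignment $(f,w) \mapsto [Q_0:\ldots:Q_m]$ is a morphism to the projective space of $(m+1)$-tuples of polynomials of degree at most $e'$. Making $Q_0$ monic and translating $w$ are regular operations, so the claim follows.

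The sections $\sigma_{i,\nu}$ with $\nu \geq 1$ have no common zero. Indeed at such a zero we would have $Q_i=q_{i,0}w^{e'}$ for all $i$. Then $C_0$ would be contracted and would carry exactly one branch, which contradicts stability.

Set $\sigma_{i,\nu}=0$ for $e'<\nu \leq e$. We obtain a morphism from $\ev^{-1}(F\setminus\Sigma)$ to a weighted projective space, where $\sigma_{i,\nu}$ has weight $\nu \geq 1$. Let $V$ be spanned by the monomials of a fixed, sufficiently divisible weight, so that these monomials embed the weighted projective space. Property (1) holds by construction. The coefficients $q_{i,0}$ are the affine coordinates of $x$, and on $U_x$ we have $Q_i=P_i$. So a point of $U_x$ is determined by its $H$-degree and its image under $\Phi$. This proves (2).
\end{proof}

\subsection{A dimension estimate}

We have no control on the dimension of $M_x$. However the morphism $\Phi$ forgets all the moduli that do not come from free curves:

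\begin{lemma} \label{lemmadimension}
Under the Assumption \ref{assumption}, let $x \in F\setminus\Sigma$, and let $W \subset M_x$ be an irreducible closed subvariety parametrising maps of class $\beta \in H_2(F,\Z)$. Then there exist a free class $\beta'$ and an effective $1$-cycle $R$ such that $\beta=\beta'+[R]$ and
$$
\dim\Phi(W) \leq \deg\beta'-2.
$$
If $W \cap U_x=\emptyset$, they can be chosen such that $R \neq 0$ or the inequality is strict.
\end{lemma}

\begin{proof}
Let $(C,s,f)$ be a point of $W$, and set $\beta_0:=f_*[C_0]$. Number the branches such that $f(p_j) \notin \Sigma$ exactly for $j=1,\ldots,l$. For $j \leq l$ choose a non-contracted component $C_j$ of the $j$-th branch which is as close as possible to $C_0$. Its image contains $f(p_j)$, so $f|_{C_j}$ is free. Denote its class by $\beta_j$. The restriction $f|_{C_0}$ is free or constant, since $x \notin \Sigma$.

Attach $C_1,\ldots,C_l$ directly to $C_0$ at the points $p_1,\ldots,p_l$. We obtain a map from a tree of rational curves such that the pull-back of $T_F$ is globally generated on every component. This map is not constant: if $C_0$ is contracted, then all the $p_j$ are mapped to $x$, so $l \geq 2$ by stability. By \cite[II.7.6]{Kol96} it deforms to a free morphism. Thus
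$$
\beta' := \beta_0+\beta_1+\ldots+\beta_l
$$
is a free class, and $\deg\beta' \geq \deg\beta_0+2l$. Let $R$ be the image cycle of the remaining components of $C$.

There are only finitely many possibilities for $l$, the $e_j$ and the $\beta_j$. So we may suppose that they are constant on a dense constructible subset $W^\circ \subset W$. We claim that
\begin{equation} \label{equationcount}
\dim\Phi(W^\circ) \leq \deg\beta_0-2+l.
\end{equation}
By Lemma \ref{lemmacontraction}(1) it suffices to count the parameters for $(C_0,s,f|_{C_0})$ and the points $p_j$. Suppose first that $f|_{C_0}$ is free. The pointed free maps of class $\beta_0$ sending $s$ to $x$ depend on $\deg\beta_0-2$ parameters, and $p_1,\ldots,p_l$ add at most $l$. The other points $p_j$ lie in $(f|_{C_0})^{-1}(\Sigma)$. This set is finite because $x \notin \Sigma$, so they add no parameter. If $f|_{C_0}$ is constant, then $\beta_0=0$ and the data consist of $l+1$ distinct points on $\PP^1$. These have $l-2$ moduli. This proves \eqref{equationcount}, and we obtain
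$$
\dim\Phi(W) \leq \deg\beta'-2-l.
$$
Finally, if $C$ is reducible and $l=0$, then $R$ contains the image of a branch. Hence $R \neq 0$.
\end{proof}

\subsection{Proof of Theorem \ref{theoremGW}}

\begin{proof}
Set $k:=\deg\beta-2$. If $X$ is not uniruled, there is no free class and $M_x(\beta)$ is empty for a very general point $x$. Then $N_\beta=0$ by (GW2) and there is nothing to prove. So suppose that $X$ is uniruled.

{\em Step 1. Reduction to a fibre.}
Let $F$ be a very general fibre of the MRC-fibration, and embed it in a projective space. Every stable map of genus zero whose image meets $F$ factors through $F$. If it has class $\beta$ in $X$, its area is fixed, so its $H$-degree is at most some integer $e$. Choose $\Sigma$ as in Assumption \ref{assumption}, and let $x \in F\setminus\Sigma$. Then $M_x(\beta)$ is a union of connected components of $M_x$. A positive multiple of $\psi$ is the pull-back by $\Phi$ of the hyperplane class.

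{\em Step 2. Proof of (1).}
If $N_\beta \neq 0$, then $\psi^k \neq 0$ in $H^{2k}(M_x(\beta),\Q)$ by (GW2). Hence some irreducible component $W$ of $M_x(\beta)$ satisfies $\dim\Phi(W) \geq k$. Lemma \ref{lemmadimension} gives a free class $\beta'$ of degree at least $k+2=\deg\beta$ such that $\beta-\beta'$ is effective.

{\em Step 3. Proof of (2).}
The free curves of class $\beta$ cover a non-empty open subset of $X$. We choose $F$ and $x$ such that $x$ lies in this subset. Then $U:=M_x(\beta) \cap U_x$ is not empty. Set $\partial:=M_x(\beta)\setminus U$.

We claim that every irreducible component $W$ of $\partial$ satisfies $\dim\Phi(W)<k$. Otherwise Lemma \ref{lemmadimension} gives a decomposition $\beta=\beta'+[R]$ in $H_2(X,\Z)$, where $\beta'$ is free and
$$
\deg\beta' \geq \dim\Phi(W)+2 \geq \deg\beta \geq d.
$$
By minimality we have $\omega\cdot\beta' \geq \omega\cdot\beta$, so $R=0$ and $\beta'=\beta$. By the last statement of the lemma the first inequality above is then strict, a contradiction.

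Let $\Lambda \subset \PP(V^*)$ be a general linear subspace of codimension $k$. By the claim $\Phi^{-1}(\Lambda) \cap M_x(\beta)$ is a compact subset of $U$. So $\psi^k$ is the image of a class with compact support in $U$, and by (GW3) we can compute $N_\beta$ with the fundamental class of $U$. The orbifold $U$ has dimension $k$, and $\Phi|_U$ has finite fibres. Therefore $\Phi^{-1}(\Lambda) \cap U$ is a non-empty finite set. Each of its points contributes a positive rational number, so $N_\beta>0$.
\end{proof}

\begin{remark} \label{remarkexamples}
For curves of degree $e$ in $\PP^n$, the morphism of Lemma \ref{lemmacontraction} is birational onto the weighted projective space in which the weight $1$ occurs $n$ times and each of the weights $2,\ldots,e$ occurs $n+1$ times. We recover the known value $N_\beta=1/(e!)^{n+1}$.

On the Hirzebruch surface $\mathbb F_2$, let $\beta$ be the sum of a fibre and the negative section $E$. Deforming to $\PP^1\times\PP^1$ we find $N_\beta=1$, although $E\cdot\beta=-1$. So one cannot always take $\beta'=\beta$ in Theorem \ref{theoremGW}(1).
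\end{remark}

\section{The pseudoeffective threshold} \label{sectionthreshold}

\subsection{Reduction to the MRC-fibre}

\begin{lemma} \label{lemmafibre}
Let $X$ be a uniruled compact K\"ahler manifold, and let $\alpha$ be a K\"ahler class on $X$. Suppose that $K_F+\alpha|_F$ is pseudoeffective for the general fibre $F$ of the MRC-fibration. Then $K_X+\alpha$ is pseudoeffective.
\end{lemma}

\begin{proof}
We argue as in \cite[Lemma 3.3]{HP15}. Resolve the MRC-fibration by a modification $\mu: Y \to X$ which is an isomorphism near the general fibre, with $Y$ a compact K\"ahler manifold. Let $\eta$ be a K\"ahler class on $Y$. For $\varepsilon>0$, Theorem \ref{theoremCH} applies to the morphism $Y \to Z$ and the K\"ahler class $\mu^*\alpha+\varepsilon\eta$. Letting $\varepsilon$ tend to zero we see that $K_{Y/Z}+\mu^*\alpha$ is pseudoeffective. The class $K_Z$ is pseudoeffective by Theorem \ref{theoremBDPP}(2). Hence $K_Y+\mu^*\alpha$ is pseudoeffective, and so is its direct image $K_X+\alpha$.
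\end{proof}

\subsection{Bend-and-break with cotangent line classes}

Let $C$ be a smooth projective curve of genus $g$ over an algebraically closed field, and let $F$ be a smooth projective variety over this field. Fix distinct points $c_1,\ldots,c_k \in C$ and points $x_1,\ldots,x_k \in F$. Let $T$ be an irreducible locally closed subvariety of the scheme of morphisms $C \to F$ sending $c_i$ to $x_i$.

The graphs of these morphisms are $k$-pointed stable maps of genus $g$ to $F\times C$. In every characteristic the stack of stable maps is proper, with finite diagonal and projective coarse space \cite{AO01}. So there exists a normal projective variety $\overline T$, with a dominant generically finite rational map to $T$, over which the graphs extend to a family of stable maps
$$
\sC \to \overline T, \qquad \sC \to F\times C.
$$
The marked section $s_i$ is mapped to $(x_i,c_i)$. Every fibre consists of one component mapping isomorphically onto $C$ and of rational trees attached to it. Let $\sL_i$ be the cotangent line bundle along $s_i$. The differential of $\sC \to C$ along $s_i$ is a non-zero section of $\sL_i\otimes T_{c_i}C$. Its divisor $D_i$ is supported exactly on the locus where $s_i$ lies on one of the trees.

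\begin{lemma} \label{lemmanefbig}
The divisors $D_i$ are nef and big.
\end{lemma}

\begin{proof}
Let $B \to \overline T$ be a morphism from a smooth projective curve. Let $S$ be the irreducible component of $\sC\times_{\overline T}B$ containing the section $s_i$. The surface $S$ is smooth along $s_i$, and $D_i\cdot B=-s_i^2$.

Suppose that $S \to F\times C$ is not constant. The pull-back of an ample divisor is then nef, not numerically trivial, and orthogonal to $s_i$. The Hodge index theorem on a resolution of $S$ gives $s_i^2 \leq 0$. If $S \to F\times C$ is constant, we mark the nodes where $S$ meets the other components, after a finite base change. This makes $S \to B$ a family of stable pointed rational curves. The cotangent line classes on $\Mbar_{0,l}$ are nef \cite{Kap93}, so again $s_i^2 \leq 0$. Thus $D_i$ is nef.

Over $\overline T\setminus D_i$ the morphism $\sC \to C\times\overline T$ is an isomorphism near $s_i$. Fix local coordinates at $c_i$ and $x_i$. The Taylor coefficients at $c_i$ of the maps to $F$ are regular functions on $\overline T\setminus D_i$, hence sections of multiples of $D_i$. A morphism $C \to F$ is determined by its Taylor series, so finitely many of these functions define a generically finite map. Thus $D_i$ is big.
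\end{proof}

\begin{proposition} \label{propositionbreak}
Let $F$ be a uniruled complex projective manifold of dimension $r$, and let $H$ be a very ample divisor on $F$. For every $d \geq 2$ we have
$$
\tau(F,H)\, A_d(F,H) \leq d+r.
$$
\end{proposition}

\begin{proof}
Set $\tau:=\tau(F,H)>0$ and $e:=\lfloor (d+r)/\tau \rfloor$. We argue by contradiction, so suppose that every free class with $H\cdot\beta \leq e$ satisfies $\deg\beta \leq d-1$. We use the notation of Assumption \ref{assumption}.

{\em Step 1. Sections of $\sL$ and choice of a curve.}
Let $x \in F\setminus\Sigma$. By Lemma \ref{lemmadimension} we have $\dim\Phi(M_x) \leq d-3$; for $d=2$ this means that $M_x$ is empty. So there are $d-2$ elements of $V$ without common zero on $M_x$. Since $\ev$ is proper, there exists a dense Zariski open subset $F^\circ \subset F$ with the following property:
\begin{itemize}
\item[$(\ast)$] some positive power of $\sL$ has $d-2$ sections on $\ev^{-1}(F^\circ)$ without common zero.
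\end{itemize}
We have $(d+r)/(e+1)<\tau$. So by Theorem \ref{theoremBDPP}(1) there exist a smooth projective curve $C$, of genus $g$ say, and a morphism $f: C \to F$ whose image meets $F^\circ$, such that
\begin{equation} \label{equationslope}
(d+r)\, H\cdot f_*C < (e+1)\,(-K_F\cdot f_*C).
\end{equation}

{\em Step 2. Reduction modulo $p$.}
The stack $M$ is of finite type, and its formation commutes with base change \cite{AO01}. We can therefore spread out $F$, $H$, $F^\circ$, $f$ and the sections in $(\ast)$ over a finitely generated subring of $\C$. Specialising at a general closed point, we may suppose that $(\ast)$ and \eqref{equationslope} hold over an algebraically closed field of characteristic $p>0$, that $F$ and $C$ are smooth, and that $f(C)$ meets $F^\circ$. We will see that this is impossible.

Compose $f$ with a Frobenius morphism of degree $q$. We obtain a morphism $f_q$ from a curve of genus $g$, which we still denote by $C$. Set
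$$
k := \left\lfloor \frac{-K_F\cdot (f_q)_*C+r(1-g)}{d+r} \right\rfloor.
$$
For $q \gg 0$ we have $k \geq 1$ and, by \eqref{equationslope},
\begin{equation} \label{equationdegree}
H\cdot (f_q)_*C < (e+1)k.
\end{equation}
Choose distinct points $c_1,\ldots,c_k \in C$ such that $x_i:=f_q(c_i) \in F^\circ$. By \cite[II.1.7]{Kol96} the scheme of morphisms $C \to F$ sending $c_i$ to $x_i$ has dimension at least
$$
-K_F\cdot (f_q)_*C+r(1-g)-rk \ \geq \ dk
$$
at the point $[f_q]$. Let $T$ be an irreducible subvariety of dimension $dk$ through $[f_q]$, and construct $\overline T$ and the $D_i$ as above.

{\em Step 3. Breaking at all the marked points.}
By Lemma \ref{lemmanefbig} we have
$$
D_1^d\cdots D_k^d>0.
$$
The intersection product $D_1\cdots D_k$ is represented by a cycle supported on $D_1 \cap \ldots \cap D_k$. Hence there exists an irreducible subvariety $W \subset D_1 \cap \ldots \cap D_k$ such that
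\begin{equation} \label{equationnonzero}
D_1^{d-1}\cdots D_k^{d-1}\cdot W \neq 0.
\end{equation}
In the general curve parametrised by $W$, each marked point $s_i$ lies on a rational tree attached at $c_i$. These $k$ trees are disjoint, and by stability they have positive $H$-degree. By \eqref{equationdegree} one of them, say the first, has $H$-degree $e' \leq e$.

Replace $W$ by its normalisation and cut the family along the node where this tree is attached. We take the node as a second marked point. This gives a morphism
$$
W \to \Mbar_{0,2}(F,e')
$$
such that the first marked point is mapped to $x_1 \in F^\circ$. The cotangent line bundle at this marked point pulls back to $\sL_1|_W \simeq \sO_W(D_1)$.

{\em Step 4. Conclusion.}
Forgetting the second marked point yields a morphism $\pi: W \to \ev^{-1}(F^\circ) \subset M$. By $(\ast)$ the class $c_1(\pi^*\sL)^{d-2}$ acts as zero on the rational Chow groups of $W$. If $d=2$, the existence of $\pi$ already contradicts $(\ast)$.

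On $\Mbar_{0,2}(F,e')$, the cotangent line bundle at the first marked point is the pull-back of $\sL$ twisted by the divisor on which the two marked points coincide after stabilisation. Its restriction to this divisor is trivial. Therefore
$$
c_1(\sL_1)\cdot\big(c_1(\sL_1)-c_1(\pi^*\sL)\big)=0
$$
as an operator on the Chow groups of $W$. It follows that
$$
c_1(\sL_1)^{d-1}=c_1(\sL_1)\cdot c_1(\pi^*\sL)^{d-2}=0,
$$
which contradicts \eqref{equationnonzero}.
\end{proof}

\subsection{Proof of Theorem \ref{theoremthreshold}}

\begin{proof}
Set $\tau:=\tau(X,\omega)$. Every free class $\beta$ is non-negative on $K_X+\tau\omega$, that is
\begin{equation} \label{equationfree}
\deg\beta \leq \tau\,\omega\cdot\beta.
\end{equation}
This gives the first inequality.

Let $F$ be a general fibre of the MRC-fibration. Since $H^0(F,\Omega_F^2)=0$, the restriction $\omega_F:=\omega|_F$ is the class of an ample $\R$-divisor. Given $\varepsilon>0$, choose a $\Q$-divisor $H$ such that $H-\omega_F$ and $(1+\varepsilon)\omega_F-H$ are ample. Then
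$$
A_d(F,\omega_F) \leq A_d(F,H) \quad \mbox{and} \quad \tau(F,\omega_F) \leq (1+\varepsilon)\,\tau(F,H).
$$
The product $\tau(F,H)A_d(F,H)$ does not change when we replace $H$ by a very ample multiple. Applying Proposition \ref{propositionbreak} and letting $\varepsilon$ tend to zero, we obtain
$$
\tau(F,\omega_F)\,A_d(F,\omega_F) \leq d+r.
$$
Free curves in $F$ are free in $X$, so $A_d(X,\omega) \leq A_d(F,\omega_F)$. Setting $t:=(d+r)/A_d(X,\omega)$, we see that $K_F+t\omega_F$ is pseudoeffective. The number $t$ does not depend on $F$, so Lemma \ref{lemmafibre} yields $\tau \leq t$. This is the second inequality.
\end{proof}

\subsection{Symplectic invariance}

\begin{proof}[Proof of Corollary \ref{corollaryformula}]
If $X$ is not uniruled, all the $N_\beta$ vanish by Theorem \ref{theoremGW}(1), and $\tau(X,\omega)=0$ by Theorem \ref{theoremBDPP}(2). So suppose that $X$ is uniruled, and set $\tau:=\tau(X,\omega)$.

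If $N_\beta \neq 0$, choose $\beta'$ as in Theorem \ref{theoremGW}(1). By \eqref{equationfree} we have
$$
\deg\beta \leq \deg\beta' \leq \tau\,\omega\cdot\beta' \leq \tau\,\omega\cdot\beta.
$$
So the supremum is at most $\tau$. Conversely, let $\beta_d$ be a free class attaining $A_d(X,\omega)$. Then $N_{\beta_d} \neq 0$ by Theorem \ref{theoremGW}(2), and Theorem \ref{theoremthreshold} gives
$$
\frac{\deg\beta_d}{\omega\cdot\beta_d} \geq \frac{d}{A_d(X,\omega)} \geq \frac{d}{d+r}\,\tau.
$$
We conclude by letting $d$ tend to infinity.
\end{proof}

The cone $Q(X,\omega)$ has a similar description. Let $P \subset H_2(X,\R)$ be the closed convex hull of the classes $\beta/\deg\beta$ with $N_\beta \neq 0$.

\begin{lemma} \label{lemmaface}
Let $X$ be a uniruled compact K\"ahler manifold, and let $\omega$ be a K\"ahler class. Then $\omega$ attains its minimum on $P$ along a compact convex set $P_\omega$, and
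$$
Q(X,\omega)=\R_{\geq 0}\, P_\omega.
$$
\end{lemma}

\begin{proof}
Rescaling $\omega$ we may suppose that $\tau(X,\omega)=1$. By Corollary \ref{corollaryformula} the infimum of $\omega$ on $P$ is then $1$. A class with $N_\beta \neq 0$ is represented by an effective $1$-cycle. So $P$ consists of classes of bidimension $(1,1)$, and for every $\eta \in H^2(X,\R)$ there is a constant $c_\eta$ such that
\begin{equation} \label{equationbounded}
|\eta\cdot\gamma| \leq c_\eta\,\omega\cdot\gamma \qquad \mbox{for all} \ \gamma \in P.
\end{equation}
Thus the sublevel sets of $\omega$ in $P$ are compact, which proves the first statement.

Consider the convex sets
\begin{align*}
\mathcal E_1 &:= \{ \alpha \in H^{1,1}(X,\R) \ | \ K_X+\alpha \ \mbox{is pseudoeffective} \}, \\
\mathcal E_2 &:= \{ \alpha \in H^{1,1}(X,\R) \ | \ \alpha \geq 1 \ \mbox{on} \ P \}.
\end{align*}
A class $\gamma$ of bidimension $(1,1)$ lies in $Q(X,\omega)$ if and only if the function $\alpha \mapsto \alpha\cdot\gamma$ on $\mathcal E_1$ has a minimum at $\omega$. By convexity this condition is local near $\omega$. By Corollary \ref{corollaryformula} the sets $\mathcal E_1$ and $\mathcal E_2$ coincide in the K\"ahler cone, so we can replace $\mathcal E_1$ by $\mathcal E_2$. This shows that $P_\omega \subset Q(X,\omega)$.

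Let now $\gamma$ be a class of bidimension $(1,1)$ outside the closed convex cone $\R_{\geq 0}P_\omega$. There exists a class $\eta \in H^{1,1}(X,\R)$ which is negative on $\gamma$ and non-negative on $P_\omega$. After adding a small multiple of $\omega$, we may suppose that $\eta$ is positive on $P_\omega$. By compactness it is positive on $P \cap \{\omega \leq 1+\delta\}$ for some $\delta>0$. On the rest of $P$, the estimate \eqref{equationbounded} gives
$$
\omega+\varepsilon\eta \geq (1-\varepsilon c_\eta)(1+\delta) \geq 1
$$
for small $\varepsilon>0$. Hence $\omega+\varepsilon\eta \in \mathcal E_2$. Since $\eta\cdot\gamma<0$, we conclude that $\gamma \notin Q(X,\omega)$.
\end{proof}

In particular $Q(X,\omega)$ lies in the span of the classes of curves. If $X$ is projective, it follows from \cite{BDPP13} that $Q(X,\omega)$ coincides with the face of the algebraic cone of movable curves that is used to define $b(X,L)$.

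\begin{proof}[Proof of Theorem \ref{theoremmain}]
The first Chern class depends only on the deformation class of the symplectic form. So $\phi_*: H_2(X,\Z) \to H_2(X',\Z)$ preserves the degree. It preserves the area by hypothesis, and it preserves the numbers $N_\beta$ by (GW1). Corollary \ref{corollaryformula} now yields $\tau(X,\omega)=\tau(X',\omega')$.

If this number is positive, both manifolds are uniruled. The map $\phi_*$ sends $P_\omega$ onto the corresponding set $P_{\omega'}$ for $X'$, and we conclude by Lemma \ref{lemmaface}.
\end{proof}

\end{document}
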